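\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\oo}{\mathfrak{o}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

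\begin{document}

\title{Finiteness and lifting of Lagrangian fibrations\\ in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the finiteness theorem for Lagrangian fibrations $\pi:X\to\PP^n$ from $\C$ to all characteristics $p$ above a bound depending only on $n$. The one hypothesis is that the generic fibre is a torsor of order prime to $p$. We prove that every such fibration lifts to the Witt vectors, and that there are finitely many deformation classes in all these characteristics together.
\end{abstract}

\section{Introduction}

A smooth connected projective variety $X$ of dimension $2n$ over an algebraically closed field $k$ will be called {\em irreducible symplectic\/} if $\HH^0(X,\Omega^1)=0$ and $\HH^0(X,\Omega^2)$ is spanned by an everywhere non-degenerate form $\sigma$. Over $\C$ these are the projective irreducible holomorphic symplectic manifolds~\cite{schwald}. A {\em Lagrangian fibration\/} on $X$ is a morphism $\pi:X\to\PP^n$ whose generic fibre $P$ is a torsor under an abelian variety $A$ over $K=k(\PP^n)$, with $\sigma|_P=0$. Over $\C$ every non-trivial fibration on $X$ has this form~\cite{matsushita99,hwang,openai}. The {\em period\/} of $\pi$ is the order of $P$ in $\HH^1(K,A)$. We call $\pi$ {\em tame\/} if its period is invertible in $k$. This is automatic in characteristic zero, and also when $\pi$ has a rational section.

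Sawon~\cite{sawon} proved that complex Lagrangian fibrations of a given dimension fall into finitely many deformation classes under four hypotheses: a section, a very ample line bundle inducing a fixed polarization type, semi-stability in codimension one, and maximal variation. Kamenova~\cite{kamenova} weakened these hypotheses. Engel, Filipazzi, Greer, Mauri, and Svaldi~\cite{efgms} removed them all, proving finiteness for the total spaces even when they are singular. With the SYZ conjecture~\cite{em,openai}, this now covers all hyperk\"ahler manifolds with $b_2\geq 5$. These theorems concern characteristic zero. They cannot be applied in characteristic $p$, where an irreducible symplectic variety of dimension greater than two is not known to lift.

By a {\em family\/} of Lagrangian fibrations we mean a smooth projective scheme $\cX\to T$, with a morphism to $\PP^n_T$ and a non-degenerate relative two-form, whose geometric fibres are Lagrangian fibrations. {\em Deformation equivalence\/} is generated by families over connected schemes and, over $\C$, by analytic families of Lagrangian fibrations on compact K\"ahler manifolds. We prove the following.

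\begin{theorem}
\label{main}
For every $n$ there is an integer $p_0=p_0(n)$ with these properties.
\begin{enumerate}
\item Every tame Lagrangian fibration $\pi:X\to\PP^n$ over an algebraically closed field $k$ of characteristic $p>p_0$ lifts to a family over the Witt ring $W(k)$.
\item The tame Lagrangian fibrations of dimension $2n$, over all algebraically closed fields of characteristic zero or greater than $p_0$, fall into finitely many deformation classes.
\end{enumerate}
\end{theorem}

None of Sawon's four hypotheses is assumed, and $p_0$ does not depend on a polarization. When the period is bounded, a single algebraic family suffices.

\begin{theorem}
\label{bounded}
For every $n$ and $e$ there is an integer $p_1=p_1(n,e)$, and a family of Lagrangian fibrations over a smooth scheme $T$ of finite type over $\Z$, whose geometric fibres include every Lagrangian fibration of dimension $2n$ and period at most $e$ in characteristic zero or greater than $p_1$.
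\end{theorem}

Either one of Sawon's first two hypotheses bounds the period, and a bound on the period is necessary for the conclusion. We do not obtain an explicit value of $p_0$, and we do not treat periods divisible by $p$; see Section~4.

The proof has three steps. First we bound the height of $A$, and deduce that these abelian varieties lie in a family of finite type over $\Z$. Next we recover $X$ from its generic fibre, when the period is bounded. The minimal model program is not available over $k$, so we run it once at the generic point of the family, and show that the result accounts for all the models of the special fibres, although their Picard numbers may jump. Finally we twist an arbitrary tame fibration into one of bounded period, by an \'etale regluing that can be undone over $W(k)$.

The use of the classifying map is Sawon's. Combining it with Zarhin's trick, and then treating torsors separately, is the strategy of~\cite{efgms}, whose treatment of torsors goes back to Gross~\cite{gross}; we do not use their finiteness theorems. Reducing divisors by translations is due to Kawamata~\cite{kawamata}, and was applied to boundedness in~\cite{fhs}. Our twists are an $\ell$-adic form of those studied by Abasheva and Rogov~\cite{ar}. The deduction of liftability from boundedness over $\Z$ appears, for log del Pezzo surfaces, in~\cite{ctw}. Theorem~\ref{main} should also be compared with Deligne's lifting theorem for K3 surfaces~\cite{deligneK3}, and with the higher-dimensional results of Yang~\cite{yang} and Brantner and Taelman~\cite{bt}. The latter start from a known deformation type or from assumptions on crystalline and de Rham cohomology.

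\section{Bounding the degree}

In this section $\pi:X\to\PP^n$ is a tame Lagrangian fibration of period $m$, and $p$ is the characteristic of $k$. The condition ``prime to $p$'' is empty when $p=0$. We show that the abelian varieties $A$ are bounded, independently of $m$.

\subsection{Bounded families}

\begin{definition}
A collection of objects, defined over various algebraically closed fields, is {\em bounded\/} if, after discarding finitely many positive characteristics, its members are geometric fibres of one family over a scheme $T$ of finite type over $\Z$. For abelian varieties and torsors over $k(\PP^n)$, a family means a projective abelian scheme or torsor over an open set $\cU\subset\PP^n_T$ that surjects onto $T$.
\end{definition}

We always argue by Noetherian induction on $T$. So we may assume that $T$ is integral and dominates $\Spec\Z$, and that the points $t$ coming from our collection are dense. We may also replace $T$ by any integral scheme \'etale over it, and we call this {\em shrinking\/} $T$. Fix an embedding of $\overline{\Q(T)}$ in $\C$, and call the resulting fibre the {\em complex fibre}. Any finite amount of algebraic data over $\overline{\Q(T)}$ extends over $T$ after shrinking.

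In particular we can make $\cU$ the complement of a relative simple normal crossing divisor in a smooth projective $T$-scheme mapping to $\PP^n_T$. Finite \'etale covers of $\cU$ are then tamely ramified, since the boundary components have generic characteristic zero. We use two consequences, which we call {\em tame specialization\/} (\cite[XIII, \S2]{sga1} and~\cite[Th.\ finitude, Appendice]{sga45}).
\begin{itemize}
\item Every Galois cover of $U_t$ of degree prime to $p$ is a specialization of a cover of the geometric generic fibre. Hence the covers of $\PP^n$ of bounded degree, unramified outside a hypersurface of bounded degree, are bounded.
\item Consider a finite locally constant sheaf of $\ell$-groups on $\cU[1/\ell]$. Its cohomology on $U_t$, and on the punctured strict localizations at the generic points of the boundary, is locally constant for $t\in T[1/\ell]$. No further shrinking is needed as $\ell$ and the sheaf vary.
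\end{itemize}

A rational map from a smooth variety to a smooth proper variety is defined in codimension one, so it pulls regular forms back to regular forms. We use this repeatedly. Since the torsor $mP$ is trivial, there is a finite \'etale map $P\to A$, equivariant for multiplication by $m$. Its fibre $S$ over the origin is an $A[m]$-torsor, and $P=(S\times A)/A[m]$. Write $\omega_A$ for the space of invariant one-forms on $A$.

\begin{lemma}
\label{scalar}
Every endomorphism of $A$ acts on $\omega_A$ by a scalar in $k$.
\end{lemma}

\begin{proof}
For $\varphi\in\End(A)$, the endomorphism $1+m\varphi$ fixes $A[m]$, so it induces a rational self-map $g$ of $X$ over $\PP^n$. Then $g^*\sigma$ is a constant multiple of $\sigma$. Contraction with $\sigma$ is an isomorphism from the tangent space at the generic point of $\PP^n$ to $\omega_A$. Contraction with $g^*\sigma$ is its composite with $(1+m\varphi)^*$. Hence $1+m\varphi$ acts by a scalar, and so does $\varphi$.
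\end{proof}

\subsection{The discriminant}

Put $c=|\mathrm{GL}(2n,\Z/3)|$, and assume $p=0$ or $p>c$. Then $\nu=\sigma^n$ is a nowhere vanishing volume form. Let $D\subset\PP^n$ be a prime divisor, $R$ the strict henselization of its local ring, and $K_D$ the fraction field of $R$. Choose a local equation $u$ of $D$, and rational functions $y=(y_2,\ldots,y_n)$ restricting to a separating transcendence basis of $k(D)$. Write
$$\nu=du\wedge dy\wedge\theta_D,\qquad \theta_D\in\det\omega_A,$$
where $dy=dy_2\wedge\cdots\wedge dy_n$. By Raynaud's criterion~\cite[IX, 4.7]{sga7}, $A$ becomes semi-stable once its $3$-torsion is rational, hence over $R'=R[u^{1/c}]$. There is therefore a unique $\delta_D\in\frac{1}{c}\Z$ such that $\theta'=u^{\delta_D}\theta_D$ generates the invariant $n$-forms on the N\'eron model over $R'$. By semi-stability it remains a generator after further base change.

\begin{lemma}
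\label{local}
There is an integer $\mu\leq c$ such that $P$ has a point over $K_D(u^{1/\mu})$ and
$$1-\frac{1}{\mu}\leq\delta_D<1.$$
If $\delta_D=0$, then $P(K_D)\neq\emptyset$ and $A$ has semi-stable reduction at $D$.
\end{lemma}

\begin{proof}
The residue field $\kappa$ of $R$ may be imperfect. We first find a component of the closed fibre of $X_R$ that is generically smooth over $\kappa$ and has multiplicity prime to $p$. The \'etale scheme $S$ has degree $m^{2n}$, so over $K_D$ it has a point of some degree $r$ prime to $p$. The field of this point is $K_D(u^{1/r})$, and its closure meets the closed fibre at a $\kappa$-rational point $x$. Now $R$ contains $\kappa$, as the separable closure of $k(y)$. Since $X_R$ is regular and $x$ is rational, $X_R\otimes_\kappa\kappa'$ is regular at $x$ for every finite extension $\kappa'$. Choose $\kappa'$ so that the reduced components of the closed fibre become geometrically reduced. Factor $u$ in the local ring at $x$ and take orders along our point. This expresses $r$ as an integral combination of multiplicities, so one multiplicity $\mu$ is prime to $p$. Passing from $\kappa$ to $\kappa'$ multiplies the multiplicity of a component by a power of $p$, which is $1$ only if the component is generically smooth. We have found the required component.

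Near a general point of this component there are \'etale coordinates $z$, $y$, $x_1,\ldots,x_n$ with $u=z^\mu$. So an \'etale neighbourhood $V$ of the point is smooth over $R[u^{1/\mu}]$, and has a section. On $V$ we have
$$\theta_D=(\text{unit})\,u^{-(1-1/\mu)}\,dx_1\wedge\cdots\wedge dx_n.$$
Pass to $R''=R[u^{1/(c\mu)}]$ and identify $P$ with $A$. By the N\'eron property, the base change of $V$ maps to the N\'eron model $N''$. Hence $\theta'$ is regular on it, which gives $\delta_D\geq 1-1/\mu$. In the other direction, the rational map $N''\dashrightarrow X$ pulls $\nu$ back to
$$(\text{unit})\,u^{1-\delta_D}\,\frac{dv}{v}\wedge dy\wedge\theta',\qquad v=u^{1/(c\mu)}.$$
This form is regular, so $\delta_D<1$. It follows that $1/\mu\geq 1-\delta_D\geq 1/c$.

If $\delta_D=0$ then $\mu=1$. Let $N$ and $N'$ be the N\'eron models over $R$ and $R'$. The composite $V_{R'}\to N_{R'}\to N'$ pulls $\theta'$ back to a generator. So the homomorphism $N_{R'}\to N'$ is \'etale, and the identity component of $N$ is semi-abelian.
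\end{proof}

Let $\Delta$ be the union of the divisors $D$ at which $\delta_D>0$ or $A$ has bad reduction. At any other divisor $P$ has a $K_D$-point and $A(K_D)$ is $m$-divisible. Hence $S$ is unramified outside $\Delta$.

\begin{lemma}
\label{zarhin}
The degree of $\Delta$ is bounded in terms of $n$, and the abelian varieties $A'=(A\times A^\vee)^4$ are bounded.
\end{lemma}

\begin{proof}
Let $B$ be the normalization of $\PP^n$ in $K'=K(A[3])$. Measure the degree of a divisor on $B$ by pushing it forward to $\PP^n$. The forms $\theta_D$ are local generators of a line bundle isomorphic to $\cO(n+1)$. So the Hodge line bundle of $A$, defined on $B$ in codimension one, has degree
$$h=[K':K]\Big(n+1-\sum_D\delta_D\deg D\Big)\leq c(n+1).$$
The Hodge line bundle of $A^\vee$ has the same degree~\cite[IX, 2.4]{mb}, so that of $A'$ has degree $8h$.

By Zarhin's trick~\cite{zarhin}, $A'$ has a principal polarization over $K$. Over $K'$ it has a level three structure, so there is a rational classifying map from $B$ to the corresponding fine moduli scheme. The minimal compactification of this scheme is projective over $\Z[1/3,\zeta_3]$, with ample Hodge bundle~\cite[V.2]{fc}. Fix $w$ such that the modular forms of weight $w$ embed it, and those vanishing on the boundary cut out the boundary. Each form that is non-zero on $B$ defines an effective divisor of degree $8wh$.

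In particular $h\geq 0$, so the divisors with $\delta_D>0$ have total degree at most $c(n+1)$. At the other components of $\Delta$ the reduction is semi-stable with non-trivial toric part, by Lemma~\ref{local}. A form that vanishes on the boundary but not on $B$ shows that these have total degree at most $8wh$. This bounds $\deg\Delta$, and hence the Galois covers $B\to\PP^n$.

The coordinates of the classifying map are rational functions whose polar divisors have bounded degree. After multiplying by a polynomial of bounded degree $j$, they become sections of the pullback of $\cO(j)$ to $B$. So the classifying maps are bounded. Finally, $A'$ is determined by its classifying map together with the homomorphism $\mathrm{Gal}(K'/K)\to\mathrm{Sp}(16n,\Z/3)$.
\end{proof}

\subsection{Polarizations}

A bounded family can have unbounded direct factors, because its endomorphism rings jump. Lemma~\ref{scalar} lets us rule this out, including at supersingular points.

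\begin{proposition}
\label{albanese}
The abelian varieties $A$ attached to tame Lagrangian fibrations of dimension $2n$ are bounded. For each $e$, so are the generic fibres $P$ of period at most $e$.
\end{proposition}

\begin{proof}
The second statement follows from the first, because $S$ is then a cover of bounded degree, unramified outside $\Delta$.

Let $\cA'\to\cU\to T$ be a family containing the varieties $A'$. Let $\Lambda$ be the local system of integral first homology groups on its complex fibre, and $\oo=\End(\Lambda)$. The algebra $\oo_\Q$ is semisimple and carries a Hodge structure of weight zero. Its integral classes of type $(0,0)$ are the endomorphisms of the complex fibre~\cite[II, \S4]{hodge}. The centre $F$ of $\oo_\Q$ has type $(0,0)$, since a connected group of algebra automorphisms fixes it. Shrink $T$ so that all endomorphisms of the complex fibre extend. Tame specialization gives $\End(A'_t)\subset\oo\otimes\Z_3$ for all $t$.

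Suppose first that all of $\oo$ has type $(0,0)$. Then $\End(A'_t)_\Q=\oo_\Q$, so $A\subset A'_t$ is the image of an element of $\oo$. Up to automorphisms, the complex fibre has finitely many abelian subvarieties~\cite{loz}. After shrinking they extend to abelian subschemes of $\cA'$, and $A$ is isomorphic to a fibre of one of these.

From now on suppose that $\oo$ is not of type $(0,0)$. We claim that $F$ is a totally real field and that $\Lambda$ has finite monodromy. Choose $z\in\oo$ generating $F$, and assume that its minimal polynomial has distinct roots in $k$. It is central in $\End(A'_t)$, so it preserves $A$, and it has the same minimal polynomial there because $A'_t$ is isogenous to $A^8$. By Lemma~\ref{scalar} it acts on $\omega_A$ by a scalar $\chi$. If the minimal polynomial were reducible, then $A$ would split, up to an isogeny of degree prime to $p$, into factors with different eigenvalues. So $F$ is a field. The characteristic polynomial of $z$ on $\HH^1_{\mathrm{dR}}(A)$ is a power of its minimal polynomial, and one eigenspace contains the half-dimensional subspace $\omega_A$. Hence $[F:\Q]\leq 2$, and when equality holds $\omega_A$ is an entire eigenspace. There are three possibilities.
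\begin{itemize}
\item $F$ is imaginary quadratic. As $z$ commutes with a polarization $A\to A^\vee$, it acts on the factors $A^\vee$ as the dual of $\bar z$. So it acts by $\chi$ on $\Lie A^\vee=\HH^1_{\mathrm{dR}}(A)/\omega_A$, and thus on all of $\Lie A'_t$. By density it acts by a scalar on the Lie algebra of the complex fibre. The Hodge decomposition of $\Lambda_\C$ is then the eigenspace decomposition of $z$, which is preserved by $\oo$. This contradicts our assumption.
\item $F$ is real quadratic. Being an eigenspace, $\omega_A$ is preserved by the Gauss--Manin connection. So the Kodaira--Spencer maps of $A$, $A^\vee$, and $A'_t$ vanish, and by density so does that of the complex fibre.
\item $F=\Q$. Then $\Lambda_\C=V\otimes E$, where $V$ is an irreducible complex variation of Hodge structure and $E$ is a constant one~\cite[1.13]{monodromy}. As $\oo_\C=\End(E)$ is not of type $(0,0)$, $E$ has two Hodge types. So $V$ has only one, and again the Kodaira--Spencer map vanishes.
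\end{itemize}
In the last two cases the period map is constant, and the claim follows.

Let $G$ be the monodromy group, and invert $2|G|$ on $T$. After shrinking, $\cA'$ is the twist of an abelian scheme over $T$ by a $G$-cover of $\cU$ with geometrically connected fibres over $T$. So $A$ is the twist of an abelian variety $J$ over $k$ with an action of $G$. It suffices to find a $G$-invariant polarization of bounded degree on $J$, because the moduli stack of such objects is of finite type over $\Z$. We compare representations of $G$ over different fields by their Brauer characters.

Since $F$ is also the centre of the image of $\Q[G]$, we have $\omega_J=\rho^{\oplus a}$ with $\rho$ irreducible and self-dual. An element of $(\wedge^2\omega_J)^G$ gives a two-form on the total space of $A$, and by $P\to A$ a rational two-form on $X$. This form becomes regular in codimension one on a tame $G$-cover of $X$, which maps rationally to $J$. It is therefore regular on $X$. So it is a multiple of $\sigma$ and vanishes on $P$. As $P\to A$ is \'etale, we conclude that $(\wedge^2\omega_J)^G=0$. Hence $\rho$ is orthogonal and $a=1$. An orthogonal representation has even multiplicity in a symplectic one, so $\HH^1(J)=\rho\oplus\rho$. The invariant alternating forms on this representation form a line, spanned by a non-degenerate form.

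Let $\lambda:J\to J^\vee$ be an invariant polarization that is not divisible by any integer greater than one. It is non-zero on $J[\ell]$ for every prime $\ell$. If $\ell\neq p$ and $\ell\nmid 2|G|$, it gives a non-zero invariant alternating form on $J[\ell]$, which must be non-degenerate. So $\ell\nmid\deg\lambda$. The same argument applies to $\ell=p$, using $\HH^1_{\mathrm{dR}}(J)$, which is the Dieudonn\'e module of $J[p]$. If $\ell$ divides $2|G|$, then $\lambda$ generates the invariant alternating forms on $T_\ell J$. There are finitely many $\Z_\ell[G]$-lattices of rank $2n$, by the Jordan--Zassenhaus theorem, so the $\ell$-part of $\deg\lambda$ is bounded.
\end{proof}

\section{Finiteness}

We now pass from the generic fibre to $X$ itself, first for bounded period and then in general.

\subsection{Birational models}

Let $\cP\to\cU\to T$ be a family of torsors under an abelian scheme $\cA$. Assume that, for a dense set of points $t$, the fibre $P_t$ is either the generic fibre $P$ of a tame Lagrangian fibration $X$ or the corresponding trivial torsor $A$. After shrinking there is a compactification $f:\cY\to\PP^n_T$ of $\cP$, smooth and projective over $T$. Denote its complex fibre by $Y$.

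For $t$ in the dense set there is a separable rational map $X\dashrightarrow Y_t$ of degree prime to $p$. Pulling back forms and using generic base change, we see that $Y$ has no one-forms, and that its two-forms vanish on the general fibre of $f$. By Lemma~\ref{scalar} and density, the endomorphisms of the complex fibre of $\cA$ act by scalars on its Lie algebra. A Rosati-symmetric one acts by a real scalar, hence by the same scalar on homology, so it is an integer. Thus the generic fibre of $Y\to\PP^n$ has Picard number one.

For a $\Q$-divisor $E$ on $Y_t$, put $Y_t(E)=\Proj\bigoplus_s f_{t*}\cO(sE)$, where $s$ runs over sufficiently divisible integers.

\begin{lemma}
\label{models}
Let $G_1,\ldots,G_r$ be effective divisors on $\cY$. After shrinking $T$, there is a rational number $\epsilon>0$, and finitely many projective $\PP^n_T$-schemes, such that $Y_t(K_{Y_t}+\epsilon G|_{Y_t})$ is the fibre over $t$ of one of them, for every $t$ and every rational convex combination $G$ of the $G_j$. Moreover, $Y$ has a minimal model over $\PP^n$ whose canonical class is $\Q$-linearly trivial over $\PP^n$.
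\end{lemma}

\begin{proof}
We use a theorem of Hacon and Xu~\cite[Theorem~1.1]{hx}: if a dlt pair, projective over a normal variety, has a good minimal model over an open subset, and every log canonical centre meets the preimage of that subset, then it has a good minimal model over the whole base. As in~\cite{bchm}, we apply it to a projective bundle.

Let $q:Q=\PP(\bigoplus\cO(G_j))\to Y$ have tautological class $\xi$, and let $\Sigma$ be the sum of its coordinate hyperplanes, so that $K_Q+\Sigma\sim q^*K_Y$. The sum of the canonical sections of the $\cO(G_j)$ defines a divisor $\Gamma\in|\xi|$ containing no stratum of $\Sigma$. For small $\epsilon$ the pair $(Q,\Sigma+\epsilon\Gamma)$ is dlt, and its log canonical centres dominate $\PP^n$. Its log canonical class is $q^*K_Y+\epsilon\xi$. This is semiample over a dense open subset of $\PP^n$, because effective divisors on abelian varieties are semiample. So the pair has a good minimal model, and the multigraded algebra
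$$\mathcal{R}=\bigoplus_s\ \bigoplus_{m_1+\cdots+m_r=s\epsilon}f_*\cO\Big(sK_Y+\sum m_jG_j\Big),\qquad m_j\geq 0,$$
is finitely generated.

Spread out the minimal model, the log canonical model, and a resolution dominating $Q$ and the minimal model. On the resolution, $q^*K_Y+\epsilon\xi$ is the pullback of a relatively ample class on the log canonical model, plus an effective divisor exceptional over the minimal model. After shrinking, this holds on every fibre, the fibres of the models are normal, and the maps between them push $\cO$ forward to $\cO$. By Serre vanishing, $\mathcal{R}$ then commutes with passage to every fibre in all sufficiently divisible degrees.

So $Y_t(K_{Y_t}+\epsilon G|_{Y_t})$ is a fibre of the $\Proj$ of $\mathcal{R}$ along a ray. Locally on $\PP^n_T$, fix finitely many multihomogeneous generators. The $\Proj$ along a ray depends only on which subsets of the generators have degrees spanning a cone that contains the ray. So there are finitely many possibilities.

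For the last assertion take $r=1$ and $G_1=0$. For $t$ in our dense set, $\nu$ is the pullback of a rational form $\nu_t$ on $Y_t$. The trace of $\nu$ is regular and is a non-zero multiple of $\nu_t$, so $\nu_t$ is regular. Pulling pluricanonical forms back to $X$ shows that $\nu_t^s$ generates $f_{t*}\cO(sK_{Y_t})$. Thus $Y_t(K_{Y_t})=\PP^n$, and by density the relative canonical model of $Y$ is $\PP^n$.
\end{proof}

The Picard number of $Y_t$ can jump on a dense subset of $T$. The next lemma shows that the extra classes are not seen by the fibres of $f_t$.

\begin{lemma}
\label{invisible}
After shrinking $T$, the following holds for every $t$ and every prime $\ell$ invertible at $t$. Each class in $\HH^2(Y_t,\Q_\ell(1))$ is the sum of a class vanishing on all fibres of $f_t$ and a $\Q_\ell$-combination of restrictions of line bundles on $\cY$.
\end{lemma}

\begin{proof}
We start on the complex fibre. The sheaf $R^2f_*\cO_Y$ can be computed on the minimal model of Lemma~\ref{models}, which has rational singularities. Its canonical class is relatively $\Q$-trivial, so this sheaf is torsion-free by Koll\'ar's theorem~\cite[10.15]{kollar}. Every class in $\HH^2(Y,\cO)$ vanishes on the general fibre, and therefore over a neighbourhood of each point of $\PP^n$. Let $\Phi$ be a smooth projective variety mapping to a fibre of $f$. The kernel of $\HH^2(Y,\Q)\to\HH^2(\Phi,\Q)$ is a Hodge substructure containing $\HH^{0,2}$. So it contains the transcendental part.

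Shrink $T$ so that all line bundles on $Y$ extend to $\cY$. Fix an ample class $H$. The pairing $x\cdot x'\cdot H^{2n-2}$ is non-degenerate on the classes of these line bundles. Their orthogonal complements $\Theta_t\subset\HH^2(Y_t,\Q_\ell(1))$ form a lisse sheaf on $T[1/\ell]$, equal to the transcendental part on the complex fibre.

By resolution of singularities over $\overline{\Q(T)}$ and Noetherian induction, we find after shrinking finitely many integral schemes $Z_i\to\PP^n_T$, dominating $T$ and jointly surjective, and smooth projective $Z_i$-schemes $\Phi_i$ surjecting onto $\cY\times_{\PP^n_T}Z_i$. These choices do not involve $\ell$. Restriction from $\Theta$ to the cohomology of the fibres of $\Phi_i$ is a morphism of lisse sheaves on $Z_i[1/\ell]$. It vanishes at a complex point, hence everywhere.

Finally, if a class on a smooth projective variety vanishes on a smooth projective scheme surjecting onto a closed subscheme, then it vanishes on that subscheme. This is~\cite[III, 8.2.7]{hodge}; the proof by weights applies to $\ell$-adic cohomology, with alterations in place of resolutions. So $\Theta_t$ vanishes on every fibre of $f_t$.
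\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
We may assume $p=0$ or $p>e$, so our fibrations are tame. By Proposition~\ref{albanese} their generic fibres lie in a family $\cP$ as above. Write $\equiv$ for numerical equivalence over $\PP^n$.

We first choose the divisors $G_j$. Since $Y$ has no one-forms, the Mordell--Weil group $M$ of the complex fibre of $\cA$ is finitely generated, by the Lang--N\'eron theorem. Shrink $T$ and $\cU$ so that its elements are sections over $\cU$, and so that each divisorial component of $Y_t\setminus P_t$ is the restriction of a component of $\cY\setminus\cP$. Let $H$ be an effective ample divisor on the generic fibre of $f$. For the $G_j$ we take
\begin{itemize}
\item the closures of the pullbacks of $H$ under translation by the vertices of a fundamental parallelepiped for $M$ in $M_\Q$, and
\item finitely many effective vertical divisors whose non-negative combinations give the classes of all vertical $\Q$-divisors, modulo $f^*\cO(1)$.
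\end{itemize}
The second choice is possible because $\Pic(Y)$ is finitely generated and every vertical divisor lies over a hypersurface.

Let $\cL$ be a $\Q$-line bundle on $\cY$ that is ample on the generic fibre of $f$. That fibre has Picard number one, so there $\cL\sim_\Q a(H+\phi_H(s))$ with $a>0$ and $s\in M_\Q$, where $\phi_H$ is the polarization defined by $H$. Pulling back by a translation moves $s$ into the parallelepiped. By the theorem of the square, the result is a non-negative combination of the first group of divisors on the generic fibre. So any extension of it to $\cY$, plus any vertical divisor, is a non-negative combination of the $G_j$ modulo $f^*\cO(1)$.

Now let $X$ have generic fibre $P_t$, and let $L$ be ample on $X$. Let $\alpha$ and $\beta$ be the projections to $Y_t$ and $X$ from the normalized graph of the birational map, and put $L_Y=\alpha_*\beta^*L$. By Lemma~\ref{invisible}, $L_Y\equiv\cL|_{Y_t}$ for some $\cL$ as above. We will use the following observation. If $N\equiv 0$ on $Y_t$, then $\alpha^*N$ is the pullback of the divisor $\beta_*\alpha^*N$, by the negativity lemma, so that divisor is also $\equiv 0$. The same holds for a birational self-map of $Y_t$ over $\PP^n$.

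Change the identification of the generic fibre of $X$ with $P_t$ by the translation just found. By the observation, the new $L_Y$ is numerically equivalent to the restriction of the translated $\cL$, up to a divisor supported on $Y_t\setminus P_t$. We may therefore assume that
$$G|_{Y_t}=aL_Y+N,\qquad a>0,\quad N\equiv 0,$$
for a rational convex combination $G$ of the $G_j$.

The form $\nu$ is regular on the smooth variety $Y_t$, so it vanishes along every $\alpha$-exceptional divisor. It has no zeros on $X$. Hence all $\alpha$-exceptional divisors, and the strict transforms of all components of $K_{Y_t}=\mathrm{div}(\nu)$, are $\beta$-exceptional. Also $\alpha^*L_Y-\beta^*L$ is effective and $\alpha$-exceptional, by the negativity lemma. Thus
$$\alpha^*(K_{Y_t}+\epsilon G|_{Y_t})=\epsilon\beta^*(aL+\beta_*\alpha^*N)+E$$
with $E$ effective and $\beta$-exceptional. The divisor $aL+\beta_*\alpha^*N$ is $\pi$-ample. So $X\cong Y_t(K_{Y_t}+\epsilon G|_{Y_t})$ over $\PP^n$, and the fibrations are bounded by Lemma~\ref{models}.

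Take a family containing them. On an integral stratum where they are dense and which dominates $\Spec\Z$, generic smoothness and generic base change give a dense open set that is smooth over $\Z$ and carries a family of Lagrangian fibrations. Noetherian induction completes the proof.
\end{proof}

\subsection{Twists}

Let $j:U\to\PP^n$ be an open set over which $A$ is an abelian scheme, and let $\ell\neq p$. Put $V=V_\ell A$ and
$$\Gamma_\ell=\HH^1(\PP^n,j_*V)=\Q_\ell\otimes\varprojlim_s\HH^1(\PP^n,j_*A[\ell^s]).$$
The map $V\to A[\ell^\infty]$ gives a homomorphism $\tau:\Gamma_\ell\to\HH^1(K,A)$.

We need one consequence of the decomposition theorem~\cite{bbd}. Let $g:Z\to\PP^n$ be a smooth projective model of an $A$-torsor. An isogeny $A^\vee\to A$ identifies $R^1g_*\Q_\ell(1)$ generically with $V$. The intersection complex of $V$, placed so as to start in degree one, is a direct summand of $Rg_*\Q_\ell(1)$. A summand whose support has dimension $d<n$ starts in degree at least two. Indeed, duality exchanges the degrees $i$ and $4n-2d-i$ at the generic point of the support, while the fibre there has dimension at most $2n-d-1$. In particular
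\begin{equation}
\label{R1}
R^1g_*\Q_\ell(1)\cong j_*V.
\end{equation}

\begin{lemma}
\label{twist}
For a Lagrangian fibration $X$ and $\gamma\in\Gamma_\ell$, there is a Lagrangian fibration $X^\gamma$, \'etale locally isomorphic to $X$ over $\PP^n$, whose generic fibre has class $[P]+\tau(\gamma)$. We have $(X^\gamma)^{-\gamma}\cong X$. If $p>0$ and $X$ lifts to a family over $W(k)$, then so does $X^\gamma$.
\end{lemma}

\begin{proof}
Let $\cX$ denote either $X$ or a lift of it, and let $B$ be the corresponding base $\PP^n_k$ or $\PP^n_{W(k)}$. Choose $s$ such that $\ell^s$ exceeds the number of irreducible components of every geometric fibre of $\cX\to B$. Let $B'\to B$ be \'etale and connected. Let $g$ be the birational automorphism of $\cX_{B'}$ given by translation by a point of $\ell$-power order over the function field of $B'$. We claim that $g^{\ell^s}$ is biregular and preserves a power of a given ample bundle $L$.

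Filter the differential forms on $\cX_{B'}$ by their degree along the base. Over the generic point of $B'$, translations act trivially on the sections of the graded pieces. The order of $g$ is invertible, so $g$ fixes all regular forms. In particular it fixes $\nu$, so it is \'etale wherever it is defined, and is an isomorphism in codimension one. It permutes the vertical prime divisors with a given image in $B'$, and there are fewer than $\ell^s$ of these. So $g_1=g^{\ell^s}$ fixes every vertical divisor. The class $g_1^*L-L$ is torsion on the generic fibre. In $\Pic(\cX_{B'})_\Q$ it is therefore vertical, and fixed by $g_1$. This gives $g_1^{i*}L-L=i(g_1^*L-L)$ for all $i$. Taking $i$ to be the order of $g_1$, we get $g_1^*L\sim_\Q L$. An isomorphism in codimension one that preserves a relatively ample bundle is biregular, and the claim follows.

Write $\gamma=\ell^{-r}(\gamma_i)_i$ with $\gamma_i\in\HH^1(\PP^n,j_*A[\ell^i])$. By the claim, $j_*A[\ell^{r+s}]$ acts on $X$, a section $a$ acting as translation by $\ell^sa$. Twisting by $\gamma_{r+s}$ gives a smooth proper algebraic space $X^\gamma\to\PP^n$ with the stated generic fibre. It is unchanged if we increase $s$, or replace $(r,\gamma_i)$ by $(r+1,\ell\gamma_i)$. So it depends only on $\gamma$, and twisting by $-\gamma$ returns $X$. The gluing maps fix all forms, so $X^\gamma$ has the same global forms as $X$. A power of $L$ defines a section of the relative Picard sheaf of $X^\gamma$. This section comes from a line bundle, because $\HH^2(B,\mathbb{G}_m)=0$. Hence $X^\gamma$ is projective, and is a Lagrangian fibration.

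Now let $\Pi:\cX\to\PP^n_{W(k)}$ be a lift. Near the generic point of $\PP^n_k$ it is a torsor under a polarized abelian scheme, so some isogeny $\psi:A^\vee\to A$ lifts. By~(\ref{R1}), after increasing $r$, each $\gamma_i$ is the image under $\psi$ of a class in $\HH^1(\PP^n_k,R^1\pi_*\mu_{\ell^i})$. Proper base change, applied to $\Pi$ and to $\PP^n_{W(k)}$, gives
$$\HH^1(\PP^n_k,R^1\pi_*\mu_{\ell^i})=\HH^1(\PP^n_{W(k)},R^1\Pi_*\mu_{\ell^i}).$$
By the claim, $R^1\Pi_*\mu_{\ell^{r+s}}$ acts on $\cX$ through $\ell^s\psi$, extending its action on $X$. Twist $\cX$ by the lifted class. As before the result is smooth and projective, and has the same forms as $\cX$ on each geometric fibre. It is a lift of $X^\gamma$.
\end{proof}

\begin{lemma}
\label{period}
There is an integer $e=e(n)$ such that, outside finitely many positive characteristics, every tame Lagrangian fibration satisfies
$$e[P]\in\sum_{\ell\neq p}\tau(\Gamma_\ell).$$
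\end{lemma}

\begin{proof}
By Lemma~\ref{zarhin} and Proposition~\ref{albanese}, $A$ is a fibre of a family $\cA\to\cU\to T$, where $U=U_t$ is the complement of a hypersurface containing $\Delta$. Compactify $\cA$ to $\cY$ as in Subsection~3.1. The $\ell$-primary part of $[P]$ comes from the $\ell$-primary part $a\in\HH^1(U,A[\ell^\infty])$ of the class of $S$. Let
$$\mathrm{Sel}_\ell\subset\HH^1(U,A[\ell^\infty])\qquad\mbox{and}\qquad I_\ell\subset\HH^1(U,V)$$
consist of the classes that vanish over $K_D$ for every component $D$ of $\PP^n\setminus U$. The group $A(K_D)$ has an $\ell$-divisible subgroup of finite index, so $\HH^1(K_D,A[\ell^\infty])$ injects into $\HH^1(K_D,A)$. By Lemma~\ref{local}, $c!\,a\in\mathrm{Sel}_\ell$.

We claim that some integer $e'$, independent of $t$ and $\ell$, multiplies $\mathrm{Sel}_\ell$ into the image of $I_\ell$. By tame specialization it is enough to check this on the complex fibre, with homology local system $\Lambda$. There $\HH^1(U,\Lambda)\otimes\Q/\Z$ has finite index in $\HH^1(U,\Lambda_\Q/\Lambda)$, the quotient being the torsion in $\HH^2(U,\Lambda)$. Restriction to small loops around the divisors $D$ is a homomorphism
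$$\mathrm{res}:\HH^1(U,\Lambda)\longrightarrow\bigoplus_D\HH^1(S^1,\Lambda)$$
of finitely generated groups. So the image of $\ker(\mathrm{res}\otimes\Q)$ has finite index in $\ker(\mathrm{res}\otimes\Q/\Z)$. Since $\HH^1(S^1,\Lambda)\otimes\Q/\Z$ injects into $\HH^1(S^1,\Lambda_\Q/\Lambda)$, the claim follows.

It remains to show that the image of $I_\ell$ in $\HH^1(K,A)$ lies in $\tau(\Gamma_\ell)$. Intersection cohomology in degree one is unchanged by removing a subset of codimension two, so $I_\ell=\mathrm{IH}^1(\PP^n,V)$. By the decomposition theorem, each element of $I_\ell$ is therefore the Leray class of some $\eta\in\HH^2(Y_t,\Q_\ell(1))$ that vanishes on the general fibre. Write $\eta=\eta_1+\eta_2$ as in Lemma~\ref{invisible}. As $\eta_1$ vanishes on all fibres, its Leray class comes from $\HH^1(\PP^n,R^1f_{t*}\Q_\ell(1))=\Gamma_\ell$. The class $\eta_2$ is a $\Q_\ell$-combination of line bundles that are numerically trivial on the generic fibre. The Leray class of such a line bundle is the Kummer class of the corresponding point of $A^\vee(K)$, and all its $\Q_\ell$-multiples map to zero in $\HH^1(K,A)$. So we can take $e=c!\,e'$.
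\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $e$ from Lemma~\ref{period}. Let $p_0$ exceed $c$, $p_1(n,e)$, and the primes excluded in that lemma. The groups $\tau(\Gamma_\ell)$ are divisible, so there are finitely many classes $\gamma_\ell$ such that $[P]+\sum\tau(\gamma_\ell)$ is killed by $e$. Twisting by them in turn gives a Lagrangian fibration $X_1$ of period at most $e$. By Theorem~\ref{bounded}, $X_1$ is the fibre over a point of $T(k)$. This point lifts to $T(W(k))$, since $T$ is smooth over $\Z$. We recover $X$ from $X_1$ by the opposite twists, so $X$ lifts by Lemma~\ref{twist}. This proves the first statement.

Every fibration in the theorem is now deformation equivalent to one in characteristic zero, and hence to one over $\C$. As $T$ has finitely many components, it remains to see that over $\C$ the fibrations $X$ and $X^\gamma$ are deformation equivalent. By construction $X^\gamma$ is a locally constant function of $\gamma\in\Gamma_\ell$. So we may assume that $\gamma$ comes from $\HH^1(\PP^n,j_*\Lambda)[1/\ell]$, where $\Lambda$ is the homology local system. The gluing translations are then the exponentials of a cocycle with values in $j_*\Lambda_\Q\cong R^1\pi_*\Q$. By Matsushita's isomorphism $R^1\pi_*\cO_X\cong\Omega^1_{\PP^n}$~\cite{matsushita05}, this is a cocycle of holomorphic vertical vector fields on $X$. Scaling it joins $X$ to $X^\gamma$ in an analytic family of fibrations over $\PP^n$. This family is a degenerate twistor deformation~\cite{ar}, and all members of such a deformation are K\"ahler~\cite{sv}.
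\end{proof}

\begin{corollary}
Let $X$ be an irreducible symplectic variety of dimension $2n$ in characteristic $p>p_0(n)$ that admits a tame Lagrangian fibration. Then $X$ is simply connected, its Hodge to de Rham spectral sequence degenerates, and Kodaira vanishing holds on it. For $\ell\neq p$, its $\ell$-adic cohomology ring is that of a complex hyperk\"ahler manifold from a finite list depending only on $n$. In particular, $\HH^2(X,\Z_\ell)$ carries a Beauville--Bogomolov form satisfying the Fujiki relation.
\end{corollary}

\begin{proof}
Apply specialization of the fundamental group and smooth proper base change to the lift. Degeneration and vanishing hold for smooth projective varieties of dimension less than $p$ that lift to $W_2(k)$~\cite{di}, and $p>c>2n$.
\end{proof}

\section{The hypotheses}

\subsection{The period}

A section makes the period equal to one. A line bundle inducing a polarization of type $(d_1,\ldots,d_n)$ gives a zero-cycle of degree $n!\,d_1\cdots d_n$ on $P$, and the period divides this number. So Theorem~\ref{bounded} contains Sawon's theorem. Conversely, the period is bounded in any projective family of finite type, and it is unbounded already for complex elliptic K3 surfaces. The hypothesis of Theorem~\ref{bounded} therefore cannot be dropped.

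\begin{remark}
The proof of Theorem~\ref{main} shows that each tame fibration is \'etale locally isomorphic over $\PP^n$ to a member of one bounded family. Hence the degree of the discriminant, and the numbers and multiplicities of the components of all fibres, are bounded in terms of $n$ alone for $p=0$ or $p>p_0$.
\end{remark}

\subsection{Tameness}

We used tameness to find a generically smooth component in Lemma~\ref{local}, to pull back forms along $P\to A$, and to lift the twisting class by proper base change. It is a real restriction.

\begin{example}
A supersingular elliptic K3 surface with a section has a one-parameter family of twists of period $p$~\cite{artin}. These are not $\ell$-adic twists of a fibration with a section. The surfaces do lift, by~\cite{deligneK3}, but our argument does not reach them.
\end{example}

\begin{question}
For $p$ large in terms of $n$, does every Lagrangian fibration of period divisible by $p$ lift to a finite extension of $W(k)$?
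\end{question}

\subsection{Small characteristics}

We discarded primes each time we spread out from characteristic zero, which is why $p_0$ is not explicit. Varieties with trivial canonical bundle can fail to lift in small characteristic~\cite{hirokado}. We do not know whether this happens for Lagrangian fibrations as defined here.

\begin{question}
Do the Lagrangian fibrations of fixed dimension and period form a family of finite type over $\Z$, with no primes excluded?
\end{question}

\end{document}
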